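\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\bF{\mathbb{F}}
\def\bR{\mathbb{R}}
\def\fg{\mathfrak{g}}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\ep{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{A dimension-free gap theorem for metric solitons\\ and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension, a metric soliton or a complete Ricci shrinker whose asymptotic volume ratio (AVR) is at least $1-\frac1{400}$ is Euclidean. The gap was previously known with an unspecified constant depending on the dimension. The proof rests on an $\ep$-regularity theorem for the Nash entropy whose constants are independent of the dimension. We give two applications, neither of which needs a scalar curvature assumption: (1) a Ricci flow whose local volume ratios are at least $1-\frac1{400}$ has curvature radius bounded from below; (2) an ancient Ricci flow with AVR at least $1-\frac1{400}$ is the static Euclidean space. In particular, Anderson's gap for Ricci-flat manifolds is uniform in the dimension.
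\end{abstract}

\section{Introduction}

Noncollapsed $\bF$-limit metric solitons, which we simply call \emph{metric solitons}, are the self-similar singularity models in Bamler's theory of the Ricci flow \cite{Bam20b,Bam23}. Such a soliton is described by a metric measure space $(X,d,\nu)$. Its regular part $(\cR_X,\fg,f_0)$ is a smooth $n$-manifold of full measure, on which
\[
d\nu=(4\pi)^{-\frac n2}e^{-f_0}d\fg,\qquad \Ric+\nabla^2f_0=\tfrac12\fg,\qquad |\nabla f_0|^2+R=f_0-W .
\]
The constant $W\le0$ is the \emph{soliton entropy}. With $x_0$ a center (see \S2.2) and $\omega_n$ the volume of the Euclidean unit ball, the AVR is
\[
\cA:=\lim_{A\to+\infty}\frac{|B_\fg(x_0,A)\cap\cR_X|}{\omega_nA^n}.
\]
We use the same notation for a complete smooth shrinker, for which $\cR_X=X$. The Gaussian soliton on $\bR^n$ has $W=0$ and $\cA=1$. Our subject is how close any other soliton can come to these values.

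Anderson \cite{And90} proved that a complete Ricci-flat manifold with AVR at least $1-\ep(n)$ is Euclidean. Yokota \cite{Yo12} obtained an entropy gap for shrinkers, which Chan-Ma-Zhang \cite{CMZ24} extended to metric solitons; see also \cite{Zhang21,CZ26}. Wang-Wang \cite{WW25} proved a volume gap for shrinkers, and Wang-Zhang recently established its singular counterpart.

\begin{Theorem}[{\cite[Theorem 1.2]{WZ26}}]\label{thm WZ}
For each $n$ there is $\delta(n)>0$ such that the Gaussian soliton is the only $n$-dimensional metric soliton with $\cA\ge1-\delta(n)$.
\end{Theorem}

All these constants ultimately come from compactness arguments, which give no control as $n\to\infty$. Explicit gaps are known under extra structure, such as nonnegative curvature operator \cite{LZ18} or the K\"ahler condition \cite{LMZ26}. Honda-Mondino \cite{HM24} ask for the value of Anderson's constant and record the answer for $n\le4$. Our main result is an explicit gap, valid in all dimensions.

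\begin{Theorem}\label{thm main}
Every non-Gaussian metric soliton, and every non-Gaussian complete Ricci shrinker, of any dimension, satisfies
\[
\cA\le e^W\le e^{-1/390}<1-\tfrac1{400}.
\]
\end{Theorem}

The first inequality is due to \cite{WW25,WZ26}; the second is the new one. A single large ball is enough to detect the gap.

\begin{Theorem}\label{thm ball}
There is $\underline A(n)<\infty$ such that an $n$-dimensional metric soliton or complete shrinker is Gaussian if, for some $A\ge\underline A(n)$,
\[
|B_\fg(x_0,A)\cap\cR_X|\ge\left(1-\tfrac1{400}\right)\omega_nA^n.
\]
\end{Theorem}

\begin{Remark}
\begin{enumerate}[(1)]
\item The cone $\bR^{n-4}\times(\bR^4/\{\pm1\})$ is the blow-down of the product of $\bR^{n-4}$ with the Eguchi-Hanson space, and has $\cA=\frac12$. Hence, for every $n\ge4$, the optimal $\delta(n)$ in Theorem \ref{thm WZ} lies between $\frac1{400}$ and $\frac12$.
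\item We do not find the optimal universal bound. It cannot be smaller than $\sqrt{2/e}\approx0.858$. This number is the limit of $e^W$ for the spheres $S^n$, and of $\cA$ for the Ricci-flat cones over $S^p\times S^p$, which are blow-downs of B\"ohm's metrics \cite{Boh99}. It is a natural candidate for the sharp value, but our method does not reach it.
\end{enumerate}
\end{Remark}

Throughout, Ricci flows are connected, complete, and have bounded curvature on compact time-intervals. Hein-Naber \cite{HN14} and Bamler \cite{Bam20a} proved that the curvature is controlled wherever the pointed Nash entropy $\cN$ is at least $-\ep(n)$. Theorem \ref{thm main} follows from a dimension-free form of their theorem. Here $|\Rm|^2=\sum R_{ijkl}^2$, and $r_{\Rm}$ is the curvature radius defined in \S2.1.

\begin{Theorem}\label{thm entropy reg}
There is an absolute constant $C$ with the following property. If $(M^n,g_t)_{t\in I}$ is a Ricci flow, $[t-r^2,t]\subset I$, and $\cN_{x,t}(r^2)\ge-\frac1{390}$, then
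\[
|\Rm|(\cdot,t)\le Cr^{-2}\quad\text{on}\quad B_{g_t}(x,r/C).
\]
Moreover, $r_{\Rm}(x,t)\ge c(n)r$ for some $c(n)>0$.
\end{Theorem}

The proof uses no compactness. Its starting point is that $(\partial_t-\Delta)\cN$ measures the defect of the Fisher information of the heat kernel \cite{Bam20a}. This defect and the associated splitting maps were studied by Chow-Koirala \cite{CK26}, and by Ge \cite{Ge26} on static manifolds. We bound the defect from below by $|\Rm|^2$, using the third derivatives of a splitting map. To localize this bound we prove the gradient estimate $|\nabla\cN|^2\le-\partial_\tau\cN$, in which the dimension does not appear.

We turn to the applications. Wang-Zhang derived from their gap an $\ep$-regularity theorem and a gap theorem for ancient flows \cite[Theorems 1.4 and 1.6]{WZ26}, both assuming a type-I bound $R\le R_0/(t_0-t)$. We remove this assumption and make the volume threshold universal.

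\begin{Theorem}\label{thm volume reg}
There is $\ep=\ep(n)>0$ such that the following holds. If $(M^n,g_t)_{t\in I}$ is a Ricci flow, $[t-r^2,t]\subset I$, and
\[
|B_{g_t}(x,s)|_{g_t}\ge\left(1-\tfrac1{400}\right)\omega_ns^n\quad\text{for all}\quad s\in[\ep r,r],
\]
then $r_{\Rm}(x,t)\ge\ep r$.
\end{Theorem}

\begin{Theorem}\label{thm ancient}
Let $(M^n,g_t)_{t\le0}$ be an ancient Ricci flow and $x\in M$. Then
\begin{equation}\label{eq ancient}
\limsup_{A\to+\infty}\frac{|B_{g_0}(x,A)|_{g_0}}{\omega_nA^n}\le\lim_{\tau\to+\infty}e^{\cN_{x,0}(\tau)}.
\end{equation}
If the left-hand side is at least $1-\frac1{400}$, then the flow is the static Euclidean space.
\end{Theorem}

\begin{Corollary}\label{cor anderson}
A complete Ricci-flat manifold of any dimension with AVR at least $1-\frac1{400}$ is Euclidean.
\end{Corollary}

In \cite{WZ26} the type-I bound is used to follow a ball backward along world-lines. We transport the ball by the conjugate heat kernel instead, into a sublevel set of the potential function. This requires no upper curvature bound.

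\section{Preliminaries}

The letters $C,c$ denote positive absolute constants; any dependence on $n$ is displayed.

\subsection{Heat kernel and Nash entropy}

Let $(M^n,g_t)_{t\in I}$ be a Ricci flow and $\Box=\partial_t-\Delta$. On tensors, $\partial_t$ is taken in Uhlenbeck's gauge, so that $\Box\,du=d\,\Box u$. For $\tau=t-s>0$ write
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s=(4\pi\tau)^{-\frac n2}e^{-f}dg_s,\qquad S=\Ric+\nabla^2f-\frac{g}{2\tau},
\]
where $K$ is the heat kernel. The Nash entropy and the \emph{Fisher defect} are
\[
\cN_{x,t}(\tau)=\cN^*_s(x,t)=\int f\,d\nu_{x,t;s}-\frac n2,\qquad
\Phi_s(x,t)=n-2\tau\int|\nabla_x\log K|^2\,d\nu_{x,t;s}.
\]
If $w$ is bounded and locally Lipschitz, and $\Box w\le F$ in the sense of distributions with $F$ bounded, then
\begin{equation}\label{eq duhamel}
w(x,t)\le\int w\,d\nu_{x,t;s}+\int_s^t\!\int F\,d\nu_{x,t;t'}\,dt'.
\end{equation}

We let $r_{\Rm}(x,t)$ be the supremum of all $r$ such that $[t-r^2,t]\subset I$ and $|\Rm|\le r^{-2}$ on $B_{g_t}(x,r)\times[t-r^2,t]$. In \cite{Bam20a,WZ26} the neighborhood also extends forward in time. Our theorems hold for that definition too, after decreasing $c(n)$ and $\ep(n)$, by noncollapsing \cite[Theorem 6.1]{Bam20a} and pseudolocality \cite[Theorem 10.3]{Per02}.

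We collect the facts we need from \cite{Bam20a}. For their validity on noncompact manifolds, see the appendix of \cite{Bam21}.

\begin{Theorem}[{\cite[\S4, \S5, Theorem 8.1, Proposition 9.5, Theorem 10.4]{Bam20a}}]\label{thm bamler}
\leavevmode
\begin{enumerate}[(a)]
\item $\cN=\cN_{x,t}(\tau)$ is nonpositive and nonincreasing in $\tau$, and
\[
\partial_\tau\cN=\int(|\nabla f|^2+R)\,d\nu-\frac n{2\tau},\qquad \partial_\tau^2(\tau\cN)=-2\tau\int|S|^2d\nu.
\]
\item $\Phi_s\ge0$ and $\Box\cN_s^*=-\dfrac{\Phi_s}{2(t-s)}$.
\item Let $G(a)=\int_{-\infty}^a(4\pi)^{-1/2}e^{-z^2/4}dz$. For every Borel set $E\subset M$,
\[
G^{-1}\big(\nu_{y,t;t-1}(E)\big)\le G^{-1}\big(\nu_{x,t;t-1}(E)\big)+d_{g_t}(x,y).
\]
\item If $[t-2r^2,t]\subset I$, then $|B_{g_t}(x,r)|_{g_t}\le C(n)e^{\cN_{x,t}(r^2)}r^n$.
\item If $r_{\Rm}(x,t)\ge r$, then $\int d_{g_{t-r^2}}(x,\cdot)\,d\nu_{x,t;t-r^2}\le C(n)r$.
\item For $\ep,Y>0$ there is $\delta(n,\ep,Y)>0$ such that $r_{\Rm}(x,t)\ge r$ and $\cN_{x,t}(r^2)\ge-Y$ imply $\cN_{x,t}(\delta r^2)\ge-\ep$.
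\end{enumerate}
\end{Theorem}

\subsection{Noncollapsed $\bF$-limit metric solitons}

Let $(M^i,g^i_t)_{t\in(-T_i,0]}$ be $n$-dimensional Ricci flows with $T_i\to T\in(3,+\infty]$, and let $x_i\in M^i$ satisfy
\begin{equation}\label{eq limN}
\lim_{i\to\infty}\cN_{x_i,0}(\tau)=W>-\infty\quad\text{for all}\quad\tau\in(0,T).
\end{equation}
By \cite[Theorem 7.4]{Bam23} and \cite[Theorems 2.5, 2.18]{Bam20b}, a subsequence of these flows, paired with $\nu_{x_i,0;t}$, has a self-similar $\bF$-limit. By definition, the metric solitons are the limits obtained in this way. The model $(X,d,\nu)$ is the slice $t=-1$, and the soliton entropy is $W$. The metrics $g^i_{-1}$ and the potentials $f_i$ of $\nu_{x_i,0;-1}$ converge smoothly to $\fg$ and $f_0$ on compact subsets of $\cR_X$. Moreover $\nu(\cR_X)=1$ and $R\ge0$. If $W=0$, the soliton is Gaussian \cite[Proposition 6.1]{CMZ24}.

Put $\rho=2\sqrt{f_0-W}$. A \emph{center} $x_0\in\cR_X$ in the sense of \cite{CMZ24} satisfies
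\begin{equation}\label{eq rho}
\rho\le d(x_0,\cdot)+C(n).
\end{equation}
The limit defining $\cA$ exists by \cite[Corollary 3.3]{DWZ26}. Let $V(s)$ be the volume of $\{\rho\le s\}\subset\cR_X$, and let $U(s)$ be the integral of $R$ over this set. By \cite[Lemma 8.4]{CMZ24}, these functions are finite and locally absolutely continuous, and
\begin{equation}\label{eq VU}
nV-sV'=2U-\frac4sU',\qquad 0\le U\le\frac n2V.
\end{equation}
For a complete smooth shrinker, $x_0$ is a minimum point of $f_0$. In that case $\rho$ is proper and $1$-Lipschitz, and \eqref{eq rho} and \eqref{eq VU} are due to Cao-Zhou \cite{CZ10}.

\section{A dimension-free AVR gap theorem for metric solitons}

We first prove Theorem \ref{thm entropy reg}, and then deduce Theorems \ref{thm main} and \ref{thm ball}.

\subsection{A gradient estimate for the Nash entropy}

Bamler \cite[Theorem 5.9]{Bam20a} bounds $|\nabla\cN|^2$ by $\frac n{2\tau}-\inf R$. In view of Theorem \ref{thm bamler}(a), the next lemma refines his bound.

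\begin{Lemma}\label{lem gradient}
If $t-\tau>\inf I$, then $|\nabla_x\cN_{x,t}(\tau)|^2\le-\partial_\tau\cN_{x,t}(\tau)$.
\end{Lemma}

\begin{proof}
Fix a unit vector $v\in T_xM$, and write $K=K(x,t;\cdot,t-\tau)$ and $d\nu=K\,dg_{t-\tau}$. Let $Y$ be the vector field given by the heat kernel on $1$-forms, so that
\[
\alpha_{(x,t)}(v)=\int\alpha(Y)\,dg_{t-\tau}
\]
for all bounded solutions of $\Box\alpha=0$. It solves $\partial_\tau Y=\Delta Y-RY$. Since $|\alpha|$ is a subsolution of the heat equation, $|Y|\le K$. Taking $\alpha=du$ with $\Box u=0$ shows that $\Div Y=-\partial_vK$, where $\partial_v$ acts on $x$.

Set $Z=Y/K$. Then $|Z|\le1$, and a direct computation gives
\[
(\partial_\tau-\Delta+R)(K|Z|^2)=-2K|\nabla Z|^2.
\]
Integrating against cut-off functions that exhaust $M$, we get
\begin{equation}\label{eq Z}
\int_0^\tau\!\int|\nabla Z|^2d\nu\,d\tau'\le\frac12.
\end{equation}
Thus $\nabla Z$, $\nabla f$ and $\nabla^2f$ lie in $L^2(d\nu\,d\tau)$ on compact intervals of positive $\tau$. This justifies the integrations by parts below.

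Let $J(\tau)=\partial_v\cN_{x,t}(\tau)$. Since $\int\partial_vK\,dg=0$, we have
\[
J=\int f\,\partial_vK\,dg=\int df(Y)\,dg=\int\Div Z\,d\nu.
\]
The conjugate heat equation and the contracted Bianchi identity give
\[
-d\,\Box f=d(2\Delta f-|\nabla f|^2+R)=2e^f\Div\big(e^{-f}(\Ric+\nabla^2f)\big).
\]
Therefore
\[
J'=-\int(d\,\Box f)(Y)\,dg=-2\int\langle\nabla Z,\Ric+\nabla^2f\rangle\,d\nu=-2\int\langle\nabla Z,S\rangle\,d\nu-\frac J\tau.
\]
Also $\tau J\to0$ as $\tau\to0$, because $J^2\le\int|\nabla f|^2d\nu\le\frac n{2\tau}-\inf R$. Integrating $(\tau J)'$ and using \eqref{eq Z} and the Cauchy-Schwarz inequality, we obtain
\[
\tau^2J^2\le2\int_0^\tau\tau'^2\int|S|^2d\nu\,d\tau'\le-\tau^2\partial_\tau\cN.
\]
The last step holds because $\partial_\tau\cN\le0$ and $\partial_\tau(\tau^2\partial_\tau\cN)=\tau\partial_\tau^2(\tau\cN)=-2\tau^2\int|S|^2d\nu$.
\end{proof}

\subsection{Bounding the curvature by the entropy}

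With the convention that $R_{ijij}$ is a sectional curvature, Hamilton's equation is $\Box\Rm=\cQ$, where
\[
\cQ_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.
\]
No Ricci contraction occurs here, and so $\cQ$ can be estimated independently of $n$.

\begin{Lemma}\label{lem algebra}
In an orthonormal frame, every algebraic curvature tensor satisfies:
\begin{enumerate}[(a)]
\item $|R_{ijkl}h_{ik}h_{jl}|\le\frac1{\sqrt2}|\Rm||h|^2$ for symmetric $h$;
\item $\sum_{i,j,k}R_{ijkl}^2\le\frac12|\Rm|^2$ for each $l$;
\item $\langle\cQ,\Rm\rangle\le\frac72|\Rm|^3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Assume $|\Rm|=1$. For (a), diagonalize $h$ and apply the Cauchy-Schwarz inequality together with $2\sum_{i\ne j}R_{ijij}^2\le1$. For (b), the nonzero components with third index $l$ and those with fourth index $l$ form disjoint sets with the same sum of squares.

For (c), define self-adjoint operators on $2$-tensors by $(\mathsf Ah)_{ik}=R_{ijkl}h_{jl}$ and $(\mathsf Bh)_{ij}=R_{ijkl}h_{kl}$. Both have Hilbert-Schmidt norm $1$, and
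\[
\langle\cQ,\Rm\rangle=\tr\mathsf B^3+4\tr\mathsf A^3.
\]
The operator $\mathsf A$ preserves symmetric tensors, and by the first Bianchi identity it equals $\frac12\mathsf B$ on $2$-forms. Its eigenvalues $a_k$ on symmetric tensors thus satisfy $\sum a_k^2=\frac34$, and $a_k^2\le\frac12$ by (a). Convexity gives $\sum|a_k|^3\le(\frac12)^{3/2}+(\frac14)^{3/2}$. Hence
\[
\langle\cQ,\Rm\rangle=\tfrac32\tr\mathsf B^3+4\sum a_k^3\le2+\sqrt2<\tfrac72.\qedhere
\]
\end{proof}

The following is the main estimate. It may help to read it first with $\chi\equiv1$ and $\mu=0$.

\begin{Proposition}\label{prop main}
Let $(M^n,g_t)_{t\in[-2,0]}$ be a Ricci flow and $0\le\mu\le\frac1{2000}$. Suppose that $\chi:M\times[-1,0]\to[0,1]$ is locally Lipschitz, and that
\[
\chi(x,0)=1,\qquad|\nabla\chi|^2\le\mu,\qquad\Box\chi\le\mu\ \text{ weakly},\qquad|\Rm|\le1\ \text{ on }\{\chi>0\}.
\]
Then
\[
-\cN_{x,0}(1)\ge\tfrac1{380}|\Rm|^2(x,0)-C\mu.
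\]
\end{Proposition}

\begin{proof}
Note that $\Box\chi^2\le2\mu\chi$. Write $\Phi=\Phi_{-1}$ and
\[
m_{y,t}(\tau)=\int\chi^2|\Rm|^2\,d\nu_{y,t;t-\tau},\qquad k(a)=\int_0^are^{-3r/2}dr\ge\frac{a^2}2e^{-a},
\]
where the inequality is Jensen's.

\medskip\noindent\textbf{Claim 1.} \emph{For $(y,t)\in M\times(-1,0]$ and $\sigma=t+1$,}
\[
\sigma\Phi(y,t)\ge\int_0^\sigma k(\sigma-\tau)\,m_{y,t}(\tau)\,d\tau.
\]

\begin{proof}[Proof of Claim 1]
Abbreviate $\nu_\tau=\nu_{y,t;t-\tau}$. Identify $T_yM$ isometrically with $\bR^n$, and regard $\xi=\nabla_y\log K(y,t;\cdot,-1)$ as an element of $L^2(\nu_\sigma;\bR^n)$. Given $u_0\in C_c^\infty(M;\bR^n)$, let $u$ be the bounded solution of $\Box u=0$ with $u(\cdot,-1)=u_0$. All its derivatives are bounded. Define
\[
b(\tau)=\int|du|^2d\nu_\tau-2\tr du(y,t)+n,\qquad p(\tau)=\int_0^\tau b.
\]
We have $\tr du(y,t)=\int\langle u_0,\xi\rangle\,d\nu_\sigma$, and $\Box|u|^2=-2|du|^2$ gives $2\int_0^\sigma\int|du|^2d\nu_\tau d\tau\le\int|u_0|^2d\nu_\sigma$. Completing the square,
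\begin{equation}\label{eq p upper}
2p(\sigma)\le\int|u_0-2\sigma\xi|^2d\nu_\sigma+2\sigma\Phi(y,t).
\end{equation}

We now bound $p$ from below. Let $\lambda_1,\dots,\lambda_n\ge0$ be the singular values of $du$. The function $L\mapsto\tr\sqrt{L^{T}L+\ep}$ on matrices is smooth, orthogonally invariant and convex, being the trace norm of the block matrix $\binom{L}{\sqrt\ep\,\mathrm{Id}}$. Since $\Box\,du=0$, its value at $du$ is a subsolution of the heat equation. Applying \eqref{eq duhamel} and letting $\ep\to0$ gives $\tr du(y,t)\le\int\sum_l\lambda_l\,d\nu_\tau$. Hence
\begin{equation}\label{eq b}
b(\tau)\ge\int\sum_l(1-\lambda_l)^2d\nu_\tau\ge0.
\end{equation}

The Bochner formula gives $b'=2\int|\nabla^2u|^2d\nu_\tau$. The Hessian of each component $u^a$ solves the Lichnerowicz heat equation, so by Lemma \ref{lem algebra}(a),
\[
\Box|\nabla^2u|^2=-2|\nabla^3u|^2+4R_{ijkl}u^a_{ik}u^a_{jl}\le-2|\nabla^3u|^2+2\sqrt2\,|\Rm||\nabla^2u|^2.
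\]
Consequently,
\begin{align*}
\Box(\chi^2|\nabla^2u|^2)&\le-2\chi^2|\nabla^3u|^2+(2\sqrt2+2\mu)|\nabla^2u|^2+8\sqrt\mu\,\chi|\nabla^3u||\nabla^2u|\\
&\le-\tfrac{39}{20}\chi^2|\nabla^3u|^2+3|\nabla^2u|^2,
\end{align*}
since $2\sqrt2+322\mu<3$. Applying \eqref{eq duhamel} and using $b(0)\ge0$, we get
\begin{equation}\label{eq third}
b'(\tau)+3b(\tau)\ge\frac{39}{10}\int_0^\tau\!\int\chi^2|\nabla^3u|^2d\nu_{\tau'}\,d\tau'.
\end{equation}

The tensor $T_{ijk}=\nabla_i\nabla_j\nabla_ku$ is symmetric in $j,k$, so the Ricci identity reads $T_{ijk}-T_{jki}=\pm R_{ijkl}\nabla_lu$. Square this, sum over all indices, and use $(a_1-a_2)^2+(a_2-a_3)^2+(a_3-a_1)^2\le3\sum a_i^2$. In a frame diagonalizing $du^Tdu$, this yields
\[
3|\nabla^3u|^2\ge\sum_l\lambda_l^2\sum_{i,j,k}R_{ijkl}^2\ge|\Rm|^2\Big(\frac{10}{13}-\frac53\sum_l(1-\lambda_l)^2\Big).
\]
In the second step we used $\lambda^2\ge\frac{10}{13}-\frac{10}3(1-\lambda)^2$ and Lemma \ref{lem algebra}(b). As $\chi^2|\Rm|^2\le1$, it follows that
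\[
\tfrac{39}{10}\chi^2|\nabla^3u|^2\ge\chi^2|\Rm|^2-\tfrac{13}6\sum_l(1-\lambda_l)^2.
\]
Inserting this and \eqref{eq b} into \eqref{eq third}, and noting that $\frac{13}6<\frac94$, we arrive at
\[
p''+3p'+\tfrac94p\ge\int_0^\tau m_{y,t},\qquad p(0)=0,\quad p'(0)\ge0.
\]
The left-hand side equals $e^{-3\tau/2}(e^{3\tau/2}p)''$. Integrating twice gives $p(\sigma)\ge\int_0^\sigma k(\sigma-\tau)m_{y,t}(\tau)\,d\tau$. This bound does not involve $u_0$, so the claim follows from \eqref{eq p upper} by letting $u_0\to2\sigma\xi$ in $L^2(\nu_\sigma)$.
\end{proof}

\noindent\textbf{Claim 2.} \emph{For $\tau\in(0,1]$,}
\[
m_{x,0}(\tau)\ge\frac{e^{-7\tau/2}}{\sqrt{1+7\tau}}\,|\Rm|^2(x,0)-C\mu.
\]

\begin{proof}[Proof of Claim 2]
On $M\times[-\tau,0]$ put $q=|\Rm|$, $\beta=7(t+\tau)\in[0,7]$, and
\[
\phi=\sqrt{1+\beta}\,e^{-\beta/2}\,\frac{q^2}{1+\beta q}.
\]
Viewed as a function of the tensor $\Rm$, $\phi$ is $C^2$. On $\{q\le1\}$ its gradient is at most $C$ and its Hessian is at least $c$. Treating $q$ and $t$ as independent variables, we compute for $q\le1$
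\[
\partial_t\phi+\frac72q^2\partial_q\phi=\frac72\beta\phi\left(\frac{q^2}{1+\beta q}-\frac1{1+\beta}\right)\le0.
\]
By Lemma \ref{lem algebra}(c), therefore, $\Box\phi\le-c|\nabla\Rm|^2$ on $\{\chi>0\}$. Hence
\[
\Box(\chi^2\phi)\le-c\chi^2|\nabla\Rm|^2+C\sqrt\mu\,\chi|\nabla\Rm|+2\mu\le C\mu.
\]
Now apply \eqref{eq duhamel}. At time $-\tau$ we have $\phi=q^2$, and at $(x,0)$ we have $\phi\ge q^2e^{-7\tau/2}(1+7\tau)^{-1/2}$.
\end{proof}

By Theorem \ref{thm bamler}(a)(b), the function $-\cN^*_{-1}$ is nonnegative and $\Box(-\cN^*_{-1})=\frac{\Phi}{2(t+1)}\ge0$. It therefore dominates the heat potential of this source, by the maximum principle on an exhaustion of $M$. Claim 1, the semigroup property and Fubini's theorem now give
\begin{align*}
-\cN_{x,0}(1)&\ge\int_{-1}^0\!\int\frac{\Phi}{2(t+1)}\,d\nu_{x,0;t}\,dt
\ge\int_{-1}^0\frac1{2(t+1)^2}\int_{-1}^tk(t'+1)\,m_{x,0}(-t')\,dt'\,dt\\
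&=\int_0^1\frac{\tau\,k(1-\tau)}{2(1-\tau)}\,m_{x,0}(\tau)\,d\tau
\ge\frac14\int_0^1\tau(1-\tau)e^{\tau-1}m_{x,0}(\tau)\,d\tau.
\end{align*}
By Claim 2,
\[
-\cN_{x,0}(1)\ge\frac{|\Rm|^2(x,0)}{4e}\int_0^1\frac{\tau(1-\tau)e^{-5\tau/2}}{\sqrt{1+7\tau}}\,d\tau-C\mu.
\]
The measure $\tau(1-\tau)e^{-5\tau/2}d\tau$ on $[0,1]$ has mass $(4+36e^{-5/2})/125>0.0556$ and first moment $(356e^{-5/2}-16)/625<0.0212$. Its mean is thus less than $0.39$. By Jensen's inequality, the coefficient of $|\Rm|^2(x,0)$ is at least $0.0556/(4e\sqrt{3.73})>\frac1{380}$.
\end{proof}

\subsection{An $\ep$-regularity theorem on the Nash entropy}

We build the cut-off function in Proposition \ref{prop main} from the entropy itself.

\begin{proof}[Proof of Theorem \ref{thm entropy reg}]
We may assume $t=0$ and $r^2=2$. On $M\times[-\frac14,0]$ define
\[
\eta(y,t)=\frac1{385}+t+\max_{s\in[-1,-1/2]}\big(\cN^*_s(y,t)-(s+1)\big).
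\]
This function is locally Lipschitz, and $\eta\le\frac1{385}$. As $\eta-t$ is a maximum of subsolutions, $\Box\eta\le1$ weakly. Taking $s=-1$ shows that $\eta(x,0)\ge\kappa:=\frac1{385}-\frac1{390}$.

Suppose that $\eta(y,t)>0$, and let $s$ attain the maximum. Then $|t|$, $s+1$ and $-\cN_s^*(y,t)$ are all less than $\frac1{385}$. In particular,
\begin{equation}\label{eq small scales}
\cN_{y,t}(\tau)>-\tfrac1{385}\quad\text{for all}\quad\tau\le\tfrac12.
\end{equation}
Since $s<-\frac12$, maximality gives $\partial_s\cN^*_s(y,t)\le1$, so $|\nabla\cN_s^*|(y,t)\le1$ by Lemma \ref{lem gradient}. Thus $\eta_+$ is $1$-Lipschitz on each time-slice.

Let $\Lambda=\sup\eta_+^2|\Rm|$, which is finite. We show that $\Lambda\le C$, and may assume $\Lambda\ge1$. Put $\theta=0.999$. Choose $(y_0,t_0)$ at which $\eta_+^2|\Rm|\ge\theta\Lambda$, and set $\eta_0=\eta(y_0,t_0)$ and $Q=\Lambda/(\theta\eta_0)^2$. Then $Q\ge385^2$, and
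\[
|\Rm|\le Q\ \text{ on }\ \{\eta>\theta\eta_0\},\qquad|\Rm|(y_0,t_0)\ge\theta^3Q.
\]
Fix a smooth nondecreasing function $\psi$ equal to $0$ on $(-\infty,\theta]$ and to $1$ on $[1,\infty)$. Then $\chi=\psi(\eta/\eta_0)$ satisfies $|\nabla\chi|^2\le C\eta_0^{-2}$ and $\Box\chi\le C\eta_0^{-2}$. Shift $t_0$ to $0$ and rescale the flow parabolically by $Q$. Unless $\Lambda\le C$ already, Proposition \ref{prop main} applies at $y_0$ with $\mu=C/\Lambda$. Together with \eqref{eq small scales}, it gives
\[
\frac1{385}>\frac{\theta^6}{380}-\frac C\Lambda.
\]
Since $\theta^6/380>1/385$, we conclude that $\Lambda\le C$. Hence
\begin{equation}\label{eq curvature}
|\Rm|\le C\quad\text{on}\quad\{\eta\ge\kappa/4\}.
\end{equation}
This set contains $B_{g_0}(x,\kappa/2)\times\{0\}$, which proves the first assertion.

For the second, fix $y\in B_{g_0}(x,\kappa/4)$, so that $\eta(y,0)\ge3\kappa/4$. Let $t_1<0$ be the largest time with $\eta(y,t_1)=\kappa/2$. By \eqref{eq curvature}, $|\Rm|\le C$ on $B_{g_t}(y,\kappa/4)$ for each $t\in[t_1,0]$. If $|t_1|\le c(n)$, the usual distance distortion estimate then gives $r_{\Rm}(y,0)\ge|t_1|^{1/2}$. In that case \eqref{eq duhamel} and Theorem \ref{thm bamler}(e) yield
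\[
\frac{3\kappa}4\le\int\eta_+\,d\nu_{y,0;t_1}+|t_1|\le\frac\kappa2+C(n)|t_1|^{1/2}.
\]
So $|t_1|\ge c(n)$ in either case, and \eqref{eq curvature} applies on $B_{g_0}(x,\kappa/4)\times[-c(n),0]$.
\end{proof}

\subsection{From the entropy gap to the volume gap}

Consider a metric soliton or a complete shrinker. Following \cite{WW25,WZ26}, let
\[
h(\tau)=\int_{\cR_X}(4\pi\tau)^{-\frac n2}e^{-\rho^2/4\tau}d\fg,\qquad\text{so that}\quad h(1)=e^W.
\]
The monotonicity of $h$ is taken from those papers. We include a short proof, along with the two consequences that we need.

\begin{Lemma}\label{lem h}
The function $h$ is nonincreasing on $[1,\infty)$. Moreover:
\begin{enumerate}[(a)]
\item $V(A)\le(1+\ep)e^W\omega_nA^n$ for all $\ep>0$ and $A\ge\underline A(n,\ep)$;
\item $\nu(\{\rho\ge s\})\le2s^ne^{-s^2/4}$ for all $s\ge1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq VU}, the function $P=s^{-n}V-4s^{-n-2}U$ satisfies $P'=2s^{-n-3}(2n+4-s^2)U$. Hence
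\begin{equation}\label{eq P}
\frac{V(s)}{s^n}\ge P(s)\ge P(A)\ge\Big(1-\frac{2n}{A^2}\Big)\frac{V(A)}{A^n}\qquad\text{for}\quad\sqrt{2n+4}\le s\le A.
\end{equation}
In particular, $V$ and $U$ grow polynomially. Also $V(0)=U(0)=0$, because $\nabla f_0=0$ and $\Delta f_0=\frac n2$ on $\{\rho=0\}$. Multiplying the identity in \eqref{eq VU} by $\frac s{4\tau}e^{-s^2/4\tau}$ and integrating by parts gives
\[
\int_0^\infty\Big(\frac n2-\frac{s^2}{4\tau}\Big)e^{-s^2/4\tau}dV=\Big(1-\frac1\tau\Big)\int_0^\infty e^{-s^2/4\tau}dU.
\]
The left-hand side is $-\tau(4\pi\tau)^{n/2}h'(\tau)$, which proves the monotonicity.

By \eqref{eq P}, for large $A$,
\[
e^W\ge h(A)\ge\Big(1-\frac{2n}{A^2}\Big)\frac{V(A)}{\omega_nA^n}\int_{\sqrt{2n+4}}^A(4\pi A)^{-\frac n2}\frac s{2A}e^{-s^2/4A}\,\omega_ns^n\,ds.
\]
The last integral depends only on $n$ and $A$, and tends to $1$ as $A\to+\infty$. This proves (a). For (b), take $\tau=s^2$ in the inequality $\nu(\{\rho\ge s\})\le e^{-W}\tau^{n/2}e^{-(1-1/\tau)s^2/4}h(\tau)$.
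\end{proof}

\begin{proof}[Proof of Theorems \ref{thm main} and \ref{thm ball}]
By \eqref{eq rho} and Lemma \ref{lem h}(a),
\[
|B_\fg(x_0,A)\cap\cR_X|\le(1+\ep)e^W\omega_nA^n\quad\text{for}\quad A\ge\underline A(n,\ep).
\]
Since $e^{-1/390}<1-\frac1{400}$, both theorems follow once we show that $W>-\frac1{390}$ forces the soliton to be Gaussian.

For a metric soliton, take a sequence as in \eqref{eq limN}. For large $i$ we have $\cN_{x_i,0}(1)\ge-\frac1{390}$, and so $r_{\Rm}(x_i,0)\ge c(n)$ by Theorem \ref{thm entropy reg}. Theorem \ref{thm bamler}(f) and \eqref{eq limN} give $W\ge-\ep$ for every $\ep>0$. Thus $W=0$, and the soliton is Gaussian.

A complete shrinker might have unbounded curvature, so we treat it separately. Suppose it is not flat. Its canonical flow is $g_t=(1-t)\varphi_t^*\fg$, where $\varphi_0=\mathrm{id}$ and $\partial_t\varphi_t=(1-t)^{-1}\nabla f_0\circ\varphi_t$. For $t\le0$, the map $\varphi_t$ sends each sublevel set of $\rho$ into itself. For large $D$, let $y_D$ maximize $(D-\rho)_+^2|\Rm|$, and put $Q_D=|\Rm|(y_D)$ and $d_D=\frac12(D-\rho(y_D))$. Then
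\[
|\Rm|\le4Q_D\ \text{ on }\ B_\fg(y_D,d_D)\times(-\infty,0],\qquad d_D^2Q_D\to\infty\ \text{ as }\ D\to\infty.
\]
By \cite{CN09,LW20}, Perelman's functional satisfies $\mu(\fg,\tau)\ge W$ for all $\tau>0$. This gives noncollapsing \cite{Per02}. By Hamilton's compactness theorem \cite{Ham95}, the flows rescaled by $Q_D$ and based at $y_D$ subconverge to a complete nonflat ancient flow with bounded curvature. The bound on the $\mu$-functional is tested with compactly supported functions, so it passes to every slice of the limit. The Nash entropy is an average of values of Perelman's $\mathcal W$-functional, so on the limit it is at least $W$ at all points and scales. Theorem \ref{thm entropy reg} with $r\to\infty$ shows that the limit is flat, a contradiction. Hence the shrinker is flat, and therefore Gaussian.
\end{proof}

\section{Applications to Ricci flows}

\subsection{Volume of the final slice under $\bF$-convergence}

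The next proposition replaces the distance distortion estimate of \cite{WZ26}.

\begin{Proposition}\label{prop volume}
Suppose that \eqref{eq limN} holds with $T=+\infty$. Then
\[
\limsup_{i\to\infty}|B_{g^i_0}(x_i,1)|_{g^i_0}\le e^W\omega_n.
\]
\end{Proposition}

\begin{proof}
The hypothesis is invariant under a fixed rescaling. It therefore suffices to show, for $\ep\in(0,1)$ and $A\ge\underline A(n,\ep)$, that the balls $B_i=B_{g^i_0}(x_i,A)$ satisfy
\begin{equation}\label{eq goal}
\limsup_{i\to\infty}|B_i|_{g^i_0}\le\frac{(1+\ep)^{n+1}}{1-\ep}\,e^W\omega_nA^n.
\end{equation}
Pass to a subsequence that realizes the upper limit and converges to a metric soliton. Write $\nu^i=\nu_{x_i,0;-1}$. The convergence is smooth on $\cR_X$ and $\nu(\cR_X)=1$. Hence the distribution of $f_i$ under $\nu^i$ converges weakly to that of $f_0$ under $\nu$.

Let $s=(1+\ep)A$ and $\Omega_i=\{f_i\le W+s^2/4\}\subset M^i$. The volume of $\Omega_i$ is the $\nu^i$-integral of $(4\pi)^{n/2}e^{f_i}\mathbf 1_{\Omega_i}$, which is a bounded upper semicontinuous function of $f_i$. So Lemma \ref{lem h} gives
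\begin{align}
\limsup_{i\to\infty}|\Omega_i|_{g^i_{-1}}&\le V(s)\le(1+\ep)e^W\omega_ns^n,\label{eq Omega}\\
\limsup_{i\to\infty}\nu^i(M^i\setminus\Omega_i)&\le2s^ne^{-s^2/4}<G\big(-(1+\ep/2)A\big).\notag
\end{align}
The last inequality holds for large $A$, since $G(-a)\ge ca^{-1}e^{-a^2/4}$ when $a\ge1$. By Theorem \ref{thm bamler}(c), for large $i$ every $y\in B_i$ satisfies
\[
\nu_{y,0;-1}(M^i\setminus\Omega_i)\le G(-\ep A/2)\le\ep.
\]
The maximum principle gives $R\ge-\delta_i$ on $M^i\times[-1,0]$, where $\delta_i=\frac n{2(T_i-1)}\to0$. Thus $\int K^i(\cdot,0;z,-1)\,dg^i_0\le e^{\delta_i}$ for all $z$, and
\[
(1-\ep)|B_i|_{g^i_0}\le\int_{B_i}\int_{\Omega_i}K^i(y,0;z,-1)\,dg^i_{-1}(z)\,dg^i_0(y)\le e^{\delta_i}|\Omega_i|_{g^i_{-1}}.
\]
Together with \eqref{eq Omega}, this proves \eqref{eq goal}.
\end{proof}

\subsection{An $\ep$-regularity theorem without scalar curvature bounds}

\begin{proof}[Proof of Theorem \ref{thm volume reg}]
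Normalize $t=0$ and $r=1$, and suppose that there are counterexamples $(M^i,g^i_t,x_i)$ with $\ep_i\to0$. The volume bound at radius $\frac12$ and Theorem \ref{thm bamler}(d) give $\cN_{x_i,0}(\frac14)\ge-C(n)$.

As in \cite{WZ26}, we select a scale by the pigeonhole principle. Let $k_i=\lfloor|\log\ep_i|^{1/2}\rfloor$ and $\tau_{i,j}=\frac14e^{-jk_i}$ for $0\le j\le k_i$. For some $j<k_i$,
\[
0\le\cN_{x_i,0}(\tau_{i,j+1})-\cN_{x_i,0}(\tau_{i,j})\le C(n)/k_i.
\]
Put $r_i=(\tau_{i,j}\tau_{i,j+1})^{1/4}$. Then $r_i\to0$ and $r_i\ge\frac12\sqrt{\ep_i}$, so $r_i\in[\ep_i,1]$ for large $i$. Along a subsequence, the flows rescaled by $r_i^{-2}$ satisfy \eqref{eq limN} with $T=+\infty$ and some finite $W$. Proposition \ref{prop volume} and the volume bound at radius $r_i$ give $e^W\ge1-\frac1{400}$, whence $W>-\frac1{390}$. For large $i$ we thus have $\cN_{x_i,0}(r_i^2)\ge-\frac1{390}$, and Theorem \ref{thm entropy reg} yields
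\[
r_{\Rm}(x_i,0)\ge c(n)r_i\ge\tfrac12c(n)\sqrt{\ep_i}>\ep_i.
\]
This is a contradiction.
\end{proof}

\subsection{A universal AVR gap for ancient Ricci flows}

\begin{proof}[Proof of Theorem \ref{thm ancient}]
Let $W=\lim_{\tau\to+\infty}\cN_{x,0}(\tau)$. If $W=-\infty$, then \eqref{eq ancient} follows from Theorem \ref{thm bamler}(d). Otherwise, for any $A_i\to+\infty$, the flows $A_i^{-2}g_{A_i^2t}$ based at $x$ satisfy \eqref{eq limN} with $T=+\infty$, and \eqref{eq ancient} follows from Proposition \ref{prop volume}.

If the left-hand side of \eqref{eq ancient} is at least $1-\frac1{400}$, then $\cN_{x,0}(\tau)\ge W>-\frac1{390}$ for all $\tau$. By Theorem \ref{thm entropy reg}, $r_{\Rm}(x,0)=+\infty$, so the flow is flat. A complete flat manifold whose volume ratios do not tend to zero is $\bR^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor anderson}]
By the Bishop-Gromov inequality, every ball has volume ratio at least $1-\frac1{400}$. Suppose that the manifold is not flat. Pick points as in \S3.4, with $\rho$ replaced by the distance to a fixed point. The rescaled manifolds subconverge smoothly to a complete nonflat Ricci-flat manifold with bounded curvature and the same volume bound. Its static flow contradicts Theorem \ref{thm ancient}. So the manifold is flat, and hence Euclidean.
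\end{proof}

\end{document}
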